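# Tower-type bounds are necessary and sufficient for testing graphs against an unknown distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gishboliner and Shapira proved that a graph property is testable against an unknown vertex distribution if and only if it is hereditary and extendable. Their sample bound is of wowzer type even for one forbidden induced subgraph. We show that the true worst-case bound for finitely many forbidden induced subgraphs is a tower of polynomial height: height $O(1/\varepsilon)$ suffices, and height $\Omega(\varepsilon^{-1/2})$ is necessary for one fixed graph $H$. The construction uses the uniform distribution, so it also shows that the classical induced removal lemma requires tower-type bounds. We further extend the characterization to hypergraphs and strengthen testing to distance estimation, with polynomial loss.

## 1. Introduction

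Let $G,G'$ be $k$-uniform hypergraphs ($k\ge2$) on a nonempty finite set $V$, and let $D$ be a distribution on $V$. Put
$$d_D(G,G')=\Pr_{x_1,\dots,x_k\sim D}\big[\{x_1,\dots,x_k\}\in E(G)\triangle E(G')\big].$$
For graphs this is twice the distance used in [GS]. Let $d_D(G,\mathcal P)$ be the distance to the nearest member of the property $\mathcal P$ on $V$, or $1$ if there is none. The input $(G,D)$ is *$\varepsilon$-far* from $\mathcal P$ if $d_D(G,\mathcal P)\ge\varepsilon$.

In Goldreich's *vertex-distribution-free* (VDF) model [Go], an algorithm knows neither $D$ nor $|V|$. It draws vertices from $D$ and queries edges among them. With probability at least $2/3$, a *tester* accepts members of $\mathcal P$ and rejects $\varepsilon$-far inputs, and an *estimator* outputs $d_D(G,\mathcal P)\pm\varepsilon$. The property is *testable* or *estimable* if the number of samples needed is bounded in terms of $\varepsilon$ alone.

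A property is *hereditary* if it is closed under deleting vertices. It is *extendable* if each member is induced in a member with one more vertex. For hereditary $\mathcal P$, let $s_{\mathcal P}(\varepsilon)$ be the least $s$ such that, for every $\varepsilon$-far $(G,D)$, the set of $s$ independent samples induces a non-member with probability at least $2/3$. Write $\operatorname{tow}(0)=1$ and $\operatorname{tow}(j+1)=2^{\operatorname{tow}(j)}$, rounding real arguments down.

### Previous results

* Gishboliner and Shapira [GS] proved that a graph property is VDF-testable exactly when it is hereditary and extendable. For induced $H$-freeness they obtained a wowzer-type (iterated tower) bound and suggested that a tower might be achievable.
* For the uniform distribution, Conlon and Fox [CF] proved the induced removal lemma with a tower of height $\operatorname{poly}(1/\varepsilon)$. For non-induced removal, Fox [Fo] obtained height $O(\log(1/\varepsilon))$.
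* The best lower bounds I know of for a finite family of forbidden graphs are quasi-polynomial, $(1/\varepsilon)^{\Omega(\log(1/\varepsilon))}$. They come from Behrend-type constructions [RS, AS]. Arbitrarily large lower bounds were known for infinite families; see [GS].
* For the uniform distribution, hereditary hypergraph properties are testable (Rödl and Schacht; Austin and Tao [AT]). Carenini and Seth [CS] recently proved that testing implies estimation with polynomial loss for graphs under the uniform distribution, sharpening a theorem of Fischer and Newman.

### New results

**Theorem 1.** There are a graph $H$ and $c>0$ such that the following holds for all small $\varepsilon$. There are arbitrarily large graphs $G$ that are $\varepsilon$-far from induced $H$-freeness under the uniform distribution, and in which, for every $s$, a uniform sample of $s$ vertices contains an induced $H$ with probability at most $s^2/\operatorname{tow}(c\varepsilon^{-1/2})$.

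Taking $s=|V(H)|$ shows that $G$ has at most $|V(G)|^{|V(H)|}/\operatorname{tow}(\Omega(\varepsilon^{-1/2}))$ induced copies of $H$. Thus the Conlon–Fox bound is optimal up to the degree of the polynomial, and Fox's bound has no induced analogue. By Lemma 5 below, every VDF tester for induced $H$-freeness, even an adaptive two-sided one, needs $\operatorname{tow}(\Omega(\varepsilon^{-1/2}))$ samples.

The upper bound uses the embedding function of [GS], which goes back to Alon and Shapira. A *template* has finitely many parts, each marked "single", "clique" or "independent". Each pair of parts has a nonempty set of allowed colours from {edge, non-edge}. A graph *fits* the template if its vertices can be distributed among the parts in accordance with these data, with at most one vertex in each single part. Let $\Psi(r)$ be the least $h\ge2$ such that every template with at most $r$ parts that is fitted by a non-member of $\mathcal P$ is fitted by a non-member with at most $h$ vertices.

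**Theorem 2.** Let $\mathcal P$ be a hereditary extendable graph property, and let $g(x)=2^{x+\Psi(x)}$. Then $s_{\mathcal P}(\varepsilon)$ is at most the $O(1/\varepsilon)$-fold iterate of $g$ at $1$. In particular, if $\mathcal P$ is defined by forbidden induced subgraphs on at most $h$ vertices, then
$$s_{\mathcal P}(\varepsilon)\le\operatorname{tow}\big(h+O(1/\varepsilon)\big).$$
The implied constants are absolute.

**Theorem 3.** For a property $\mathcal P$ of $k$-uniform hypergraphs, the following are equivalent:

1. $\mathcal P$ is VDF-testable.
2. $\mathcal P$ is hereditary and extendable.
3. $\mathcal P$ is VDF-estimable.

Moreover, a tester with $q(\varepsilon)\ge1$ samples yields an estimator with $(2q(\varepsilon/8)/\varepsilon)^{O_k(1)}$ samples.

Gishboliner and Shapira [GS, §5.3] asked whether the VDF complexity of a hereditary extendable property is always close to its complexity under the uniform distribution. The answer is no.

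**Proposition 4.** For every $f:\mathbb N\to\mathbb N$ there is a hereditary extendable graph property that is testable with one-sided error and $\operatorname{poly}(1/\varepsilon)$ samples under the uniform distribution, but has $s_{\mathcal P}(1/(2m^2))>f(m)$ for all odd $m\ge3$.

We use the following observation of Goldreich [Go].

**Lemma 5.** If a hereditary $\mathcal P$ has a VDF tester with $q\ge1$ samples at distance $\varepsilon$, then $s_{\mathcal P}(\varepsilon)\le30q^2$.

*Proof.* Draw $15q^2$ samples from an $\varepsilon$-far input, forming a set $U$. Run the tester on $G[U]$ with the empirical distribution. Unless it draws the same index twice, which has probability at most $1/30$, it sees independent samples from $D$. Hence $\frac23\Pr[G[U]\in\mathcal P]\le\frac13+\frac1{30}$, so $\Pr[G[U]\in\mathcal P]\le0.55$. Two independent repetitions suffice. ∎

## 2. From inference rules to a forbidden graph

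Forbidden induced subgraphs can express rules of the form "these edges force that edge". We design rules under which a very sparse set of forbidden edges is forced to reappear after any cheap modification. Forced edits also underlie the recent counterexamples to polynomial removal for ordered matrices; see [M].

Fix finitely many binary relation symbols. An *atom* is an expression $R(\xi,\xi')$ with distinct variables. A *rule* consists of a finite set of atoms, the *body*, and one further atom, the *head*. We require that both head variables occur in the body. We also require that no two atoms of a rule, including the head, use the same unordered pair of variables.

A *structure* $A$ on a set $\Omega$ assigns a relation $R^A\subseteq\Omega^2$ to each symbol. It is *closed* if every assignment of elements to variables, not necessarily injective, that satisfies the body of a rule also satisfies its head.

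**Proposition 6.** There are finitely many symbols, including a symbol $Z$, finitely many rules, and $c_0\in(0,1)$ with the following property. For every $L\ge1$ there are arbitrarily large finite sets $\Omega$ with a closed structure $A$ such that:

**(a)** $|Z^A|\le|\Omega|^2/\operatorname{tow}(L)$.

**(b)** Let $B$ be a closed structure on $\Omega$. Call a pair *damaged* if it lies in $R^A\setminus R^B$ for some $R$. If at most $c_0|\Omega|^2/L^2$ pairs are damaged, then $Z^B\ne\emptyset$.

We prove this in Section 3.

### Proof of Theorem 1 from Proposition 6

**Types.** Take a large finite set $T$ of *types*. Give each unordered pair of distinct types an order $(t,t')$ and a symbol $R$, and say that $(t,t')$ *carries* $R$. A *typing* of a rule is an injection of its variables into $T$ under which every atom is sent to a pair carrying its symbol.

We can arrange that every symbol is carried, and that every pair carrying the head symbol of a rule extends to a typing of that rule. To see this, choose orders and symbols independently at random. Given a rule and a head pair, split the remaining types into $\Omega(|T|)$ disjoint blocks of the required size. Each block completes the typing with probability bounded away from zero, independently of the others. A union bound finishes the argument.

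**Patterns.** A *pattern* is a graph of one of the following two kinds, with vertex set contained in $T$:

1. a single edge $tt'$, where $(t,t')$ carries $Z$;
2. any graph on the types of a typed rule in which all body pairs are edges and the head pair is a non-edge.

In a graph on $\Omega\times T$, a *typed copy* of a pattern is an induced embedding of the form $t\mapsto(u_t,t)$. Define $G_A$ on $\Omega\times T$ by joining $(u,t)$ to $(v,t')$ whenever $(t,t')$ carries $R$ and $(u,v)\in R^A$. Since $A$ is closed, $G_A$ has no typed copy of a pattern of the second kind.

**The graph $H$.** Take the disjoint union of all patterns $F_1,\dots,F_p$ and number its vertices $1,\dots,N$. Add a clique $c_1,\dots,c_m$ with $m=N+|T|+1$, and join vertex $i$ to $c_1,\dots,c_i$. This graph $H$ does not depend on $L$.

**The graph $G$.** Take the disjoint union of $G_A$ and the graphs $H_j=H-V(F_j)$ for $j\le p$. If $F_j$ has a vertex of type $t$, numbered $i$, join all of $\Omega\times\{t\}$ to the vertices $c_1,\dots,c_i$ of $H_j$. Finally, replace each vertex of each $H_j$ by an independent class of $|\Omega|$ twins. Then $|V(G)|=K|\Omega|$ for a constant $K$.

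**Copies of $H$ are rare.** A clique of $G$ containing a vertex outside the classes of the $c_i$'s has at most $N+|T|$ vertices. So in an induced copy of $H$, the $m$-clique is a transversal of the clique classes of one $H_j$.

Let $i$ be the number of a vertex of $F_j$, of type $t$. The vertices of $G$ with exactly $i$ neighbours in this transversal are those of $\Omega\times\{t\}$. Hence the copy of $H$ contains a typed copy of $F_j$, which must be of the first kind. In particular it contains vertices $(u,t),(v,t')$ with $(u,v)\in Z^A$. By (a), $s$ samples contain such a pair with probability at most $s^2/\operatorname{tow}(L)$.

**$G$ is far from induced $H$-free.** Suppose that an induced $H$-free graph $G'$ arises from $G$ by changing at most $\eta|\Omega|^2$ pairs, where $\eta=c_0/(7L^2)$. Choose a random vertex from each twin class. The expected number of changed pairs among the chosen vertices is at most $\eta$. The expected number between them and $\Omega\times T$ is at most $\eta|\Omega|$. Fix a choice with none of the former and at most $3\eta|\Omega|$ of the latter. Call $u$ *spoiled* if some $(u,t)$ lies in one of the latter pairs.

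The graph $G'$ has no typed copy of any $F_j$ on unspoiled elements, because together with the chosen $H_j$ it would induce $H$.

Put $(u,v)\in R^B$ if $u,v$ are unspoiled and $(u,t)(v,t')\in E(G')$ for *every* $(t,t')$ carrying $R$. The absence of patterns of the first kind gives $Z^B=\emptyset$. If $B$ violated a rule, the edge for some pair of types carrying the head would be missing. Extending that pair to a typing would give a typed copy of the second kind. So $B$ is closed. At most $6\eta|\Omega|^2+\eta|\Omega|^2$ pairs are damaged, contradicting (b).

Thus $G$ is $\frac{2c_0}{7K^2L^2}$-far. Taking $L=\lfloor c\varepsilon^{-1/2}\rfloor$ for a small constant $c$ proves Theorem 1. ∎

## 3. Proof of Proposition 6

Each element will carry binary words at levels $0,\dots,L$, whose lengths grow like a tower. The rules will force the relation "these two words are equal" one level at a time.

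Equality of $n$-bit words lets a bounded rule check any computation of size $n$ (Lemma 8). Such computations can direct a bit-by-bit comparison of words of length $2^{n^{\Omega(1)}}$, read through an erasure code (Lemma 7). This forces equality at the next level.

### 3.1 Two tools

The first tool is the standard local decoding of a Reed–Muller code concatenated with a Hadamard code.

**Lemma 7.** Let $r\ge2$ and $n=2^r$. There are a set $\Pi$ of *positions*, identified with all bit strings of some length $O(r\log r)$, a map $C_a:\Pi\to\mathbb F_2$ for each $a\in\mathbb F_2^n$, and a relation $P\vdash i$ between sets $P\subseteq\Pi$ of size at most $64r^2$ and indices $i\in[n]$, such that:

1. if $P\vdash i$ and $C_a=C_b$ on $P$, then $a_i=b_i$;
2. every subset of $\Pi$ of density at least $7/8$ contains, for each $i$, a set $P\vdash i$;
3. the relation $P\vdash i$ is decidable in time $r^{O(1)}$.

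*Proof.* Take a field $\mathbb F$ of characteristic $2$ with $4r\le|\mathbb F|<8r$. List $\{0,1\}^r$ as $t_1,\dots,t_n$ in binary order, and let $\hat a$ be the multilinear polynomial with $\hat a(t_i)=a_i$. Put $\Pi=\mathbb F^r\times\mathbb F$ and $C_a(t,\mu)=\operatorname{Tr}(\mu\hat a(t))$.

Call $t$ *rich in $P$* if $(t,\mu)\in P$ for more than half of all $\mu$. Declare $P\vdash i$ if some line through $t_i$ contains $r+1$ points rich in $P$. Trying the lines through $t_i$ and a point occurring in $P$ gives (3).

If $C_a=C_b$ on $P$, then $\hat a=\hat b$ at each rich point. Both polynomials have degree at most $r$, which gives (1).

For a set of density at least $7/8$, at least three quarters of all points are rich in it. The lines through $t_i$ partition the other points, so one of them has at least $(|\mathbb F|-1)/2\ge r+1$ rich points. The part of the set lying over this line is the required $P$. ∎

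The second tool uses three-party secret sharing, as in "MPC in the head" [IKOS]. Consider variables $x_1,\dots,x_4$ and ten *auxiliary* variables $z_i,y_i$ ($i\in\mathbb Z/3$) and $t_1,\dots,t_4$. Consider the eleven *scopes*
$$(z_i,z_{i+1},y_i,y_{i+1}),\qquad(z_1,z_2,t_k),\qquad(x_k,t_k,z_3)\qquad(i\in\mathbb Z/3,\ k\in[4]).$$

**Lemma 8.** Let $W=\mathbb F_2^n$. Suppose $\Phi\subseteq W^4$ is decided by a Boolean circuit of fan-in two with fewer than $n$ nodes, counting the input bits that it reads. Then each scope can be given a *table* of allowed tuples over $W$ so that:

1. each coordinate of a uniform element of a table is uniform on $W$;
2. every assignment allowed by all tables has $(x_1,\dots,x_4)\in\Phi$;
3. each $(x_1,\dots,x_4)\in\Phi$ has a random allowed extension in which every auxiliary variable is uniform on $W$, and every scope is uniform on its table (conditioned on the value of $x_k$, if the scope contains $x_k$).

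*Proof.* Record the node values in $z\in W$. The gate equations and the condition that the output is $1$ read $Q(z)=0$, where $Q:W\to W$ has degree at most two. Let $\pi_k$ select the bits of $x_k$ that are read, and let $\pi'_k$ select the corresponding bits of $z$. Then $(x_1,\dots,x_4)\in\Phi$ exactly when some $z$ has $Q(z)=0$ and $\pi'_kz=\pi_kx_k$ for all $k$.

Since $Q$ is quadratic, we can write $Q(z_1+z_2+z_3)=\sum_iQ_i(z_i,z_{i+1})$. Define the tables by
$$Q_i(z_i,z_{i+1})=y_i+y_{i+1},\qquad\pi_kt_k=\pi'_k(z_1+z_2),\qquad\pi_kx_k=\pi_kt_k+\pi'_kz_3 .$$
Statement (1) follows directly from these equations. For (2), take $z=z_1+z_2+z_3$.

For (3), fix a witness $z$. Choose $z_1,z_2,y_1$ independently and uniformly, and put $z_3=z+z_1+z_2$. Solve for $y_2,y_3$, and choose each $t_k$ uniformly subject to the middle equation. The $z_i$ are uniform and pairwise independent, and each $y_i$ is uniform and independent of $(z_1,z_2,z_3)$. This gives the stated distributions. ∎

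### 3.2 The structure $A$

Let $C$ and $n_0$ be constants, chosen below. For $j\ge1$ put $r_j=\lfloor n_{j-1}^{1/C}\rfloor$ and $n_j=2^{r_j}$. The *words of level $j$* are the elements of $W_j=\mathbb F_2^{n_j}$. For $j\ge1$ we encode them by Lemma 7, with position set $\Pi_j$.

**States.** Fix $j\ge1$. A *state* is a pair $(i,P)$ with $0\le i\le n_j$, $P\subseteq\Pi_j$ and $|P|\le64r_j^2$. Words $a,b\in W_j$ *agree on $(i,P)$* if their first $i$ bits coincide and $C_a=C_b$ on $P$.

Encode a state by writing $i$ in binary and listing $P$. This uses strings of a common length $\sigma=\sigma_j$, with $r_j\le\sigma\le r_j^{O(1)}$. Invalid strings are read as $(0,\emptyset)$.

From disjoint blocks of bits of a word $x\in W_{j-1}$, read

* a *key* $\kappa(x)\in\mathbb F_{2^{7\sigma}}$,
* a polynomial $h_x$ of degree at most $3$ over that field, and
* a position $p(x)\in\Pi_j$.

These are uniform when $x$ is uniform. Let $\operatorname{st}(x,x')$ be the state given by the first $\sigma$ bits of $h_{x'}(\kappa(x))$. Define three relations on quadruples $(u,v,z,w)\in W_{j-1}^4$:

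* $\Phi_j^0$: $\operatorname{st}(u,v)=(0,\emptyset)$.
* $\Phi_j^1$: $\operatorname{st}(u,z)$ and $\operatorname{st}(v,z)$ are the same state $(i,P)$, and either $\operatorname{st}(u,v)=(i,P\cup\{p(w)\})$, or $\operatorname{st}(u,v)=(i+1,\emptyset)$ and $P\vdash i+1$.
* $\Phi_j^2$: $\operatorname{st}(u,z)=\operatorname{st}(v,z)=(n_j,\emptyset)$.

The total block length and the circuit sizes of these relations are polynomial in $r_j$. Fix an absolute constant $C$ so that they are all less than $r_j^C$, which is at most $n_{j-1}$. Then Lemma 8 applies to each relation.

For large $n_0$, the numbers $\rho_j=r_j/(2C)$ satisfy $\rho_1\ge2$ and $\rho_{j+1}=\lfloor4^{\rho_j}\rfloor/(2C)\ge2^{\rho_j}$. Hence $r_j\ge\operatorname{tow}(j)$. Put $\tau_0=0$ and $\tau_j=2^{-\sigma_j}$ for $j\ge1$. Then $\sum_j\tau_j\to0$ as $n_0\to\infty$.

**Elements.** For $j\ge0$, let $Y_j$ be the product of $W_j$ with the $33$ tables for $\Phi^0_{j+1},\Phi^1_{j+1},\Phi^2_{j+1}$. A member of $Y_j$ is a tuple of words of level $j$. Its entries are indexed by a fixed finite set $S$ of *slots*, where slot $0$ is the factor $W_j$. By Lemma 8(1), each slot is uniform on $W_j$. Put
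$$\Omega=\{0,\dots,L\}\times Y_0\times\dots\times Y_L\times[M].$$
The last factor serves only to make $\Omega$ large.

For $u\in\Omega$, call the first coordinate its *level* $\ell(u)$, and call the $Y_j$-coordinate its *$j$th label*. Write $u_{j,s}$ for the word in slot $s$ of that label. Let $\Omega_j$ be the set of elements of level $j$. When working at level $j$, we apply $\kappa,h,p,\operatorname{st}$ and $\Phi_j^e$ to elements $u$ through their words $u_{j-1,0}$.

**Relations.** In the following table, $j=\ell(v)$, $s,s'\in S$ and $b\in\mathbb F_2$.

| Atom | Meaning in $A$ |
|---|---|
| $\mathrm{Same}(u,v)$ | $\ell(u)=j$ |
| $\mathrm{Prev}(u,v)$ | $\ell(u)=j-1$ |
| $\mathrm{Top}(u,v)$ | $\ell(u)=L$ |
| $\mathrm{Eq}_{s,s'}(u,v)$ | $u_{j,s}=v_{j,s'}$ |
| $\mathrm{Bit}_{s,b}(u,v)$ | $j\ge1$ and $C_{u_{j,s}}(p(v))=b$ |
| $\mathrm{Agr}_s(u,v)$ | $j\ge1$, and $u_{j,s},v_{j,0}$ agree on $\operatorname{st}(u,v)$ |
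| $Z(u,v)$ | $u_{L,0}=v_{L,0}$ |

The relation $Z^A$ has density $2^{-n_L}$, which proves (a).

### 3.3 The rules

For $e\in\{0,1,2\}$ we define a set of atoms $\mathrm{Check}^e(u_1,\dots,u_4;\lambda)$. It has a new variable $g_\gamma$ for each scope $\gamma$, and a new variable $f_\xi$ for each auxiliary variable $\xi$. It contains all the atoms $\mathrm{Prev}(g_\gamma,\lambda)$ and $\mathrm{Prev}(f_\xi,\lambda)$.

Each entry of a scope $\gamma$ corresponds to a slot $s$, through the table of $\gamma$ for $\Phi^e$. For each such entry we add one atom:

* $\mathrm{Eq}_{s,0}(g_\gamma,f_\xi)$, if the entry is the auxiliary variable $\xi$;
* $\mathrm{Eq}_{0,s}(u_k,g_\gamma)$, if the entry is $x_k$.

By Lemma 8(2), if all these atoms hold in $A$ and $\ell(\lambda)=j$, then $j\ge1$ and $(u_1,\dots,u_4)\in\Phi^e_j$.

Write $\mathrm{Check}^e$ for $\mathrm{Check}^e(u,v,z,w;\lambda)$. Write $\mathrm{Lv}$ for the three atoms $\mathrm{Same}(v,\lambda),\mathrm{Same}(z,\lambda),\mathrm{Same}(w,\lambda)$. The rules, for all $s,s',b$, are:

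$$
\begin{aligned}
&\text{(R0)}&\mathrm{Eq}_{s,s'}(u,v)&\leftarrow\mathrm{Eq}_{s,0}(u,z),\ \mathrm{Eq}_{s',0}(v,z),\ \mathrm{Lv};\\
&\text{(R1)}&\mathrm{Agr}_s(u,v)&\leftarrow\mathrm{Lv},\ \mathrm{Check}^0;\\
&\text{(R2)}&\mathrm{Agr}_s(u,v)&\leftarrow\mathrm{Agr}_s(u,z),\ \mathrm{Agr}_0(v,z),\ \mathrm{Bit}_{s,b}(u,w),\ \mathrm{Bit}_{0,b}(v,w),\ \mathrm{Lv},\ \mathrm{Check}^1;\\
&\text{(R3)}&\mathrm{Eq}_{s,s'}(u,v)&\leftarrow\mathrm{Agr}_s(u,z),\ \mathrm{Agr}_{s'}(v,z),\ \mathrm{Lv},\ \mathrm{Check}^2;\\
&\text{(R4)}&Z(u,v)&\leftarrow\mathrm{Eq}_{0,0}(u,z),\ \mathrm{Eq}_{0,0}(v,z),\ \mathrm{Top}(z,\lambda).
\end{aligned}
$$

These rules do not depend on $L$, and none uses a pair of variables twice. The structure $A$ is closed. This follows from the definitions of the $\Phi^e_j$, from Lemma 7(1), and from the fact that agreement on a fixed state is an equivalence relation.

### 3.4 Proof of (b)

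Let $B$ be closed, and suppose that the damaged pairs have density $\delta\le c_0/L^2$. Put $\theta=1/100$ and $\theta_0=\theta/|W_0|$.

For each $j$, choose $\lambda_j\in\Omega_j$ minimizing the number of damaged pairs $(u,\lambda_j)$. Call $u$ *broken* if, for some $j$, either $(u,\lambda_j)$ is damaged or more than a $\theta_0$-fraction of $\{u\}\times\Omega_j$ is damaged. The broken elements have density at most $2(L+1)\delta/\theta_0$ in $\Omega$. Their densities $\beta_j$ in the sets $\Omega_j$ therefore satisfy
$$\sum_j\beta_j\le2(L+1)^2\delta/\theta_0\le8c_0/\theta_0 .$$
Put $C_1=3|S|^2/\theta^2$. Choose $n_0$ large and then $c_0$ small, so that
$$\sum_{j=0}^L\big(C_1\beta_j+|S|\tau_j\big)\le\theta.\tag{1}$$

We always substitute some $\lambda_j$ for $\lambda$. Every true Same, Prev or Top atom with an unbroken first argument then holds in $B$. When $z$ or $w$ plays no role in a rule, we set it equal to $v$.

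We construct sets $\emptyset=X_{-1}\subseteq X_0\subseteq\dots\subseteq X_L\subseteq\Omega$. Call an element *$j$-good* if it is unbroken and outside $X_j$. The sets will have three properties.

* **(I$_j$)** Membership in $X_j$ depends only on labels $0,\dots,j$. The density of $X_j$ is at most $\sum_{i\le j}(C_1\beta_i+|S|\tau_i)\le\theta$.
* **(II$_j$)** If $u\in\Omega$ and $v\in\Omega_j$ are $j$-good, then every atom $\mathrm{Eq}_{s,s'}(u,v)$ true in $A$ is true in $B$.
* **(III$_j$)** If $j<L$ and $(u_1,\dots,u_4)\in\Phi^e_{j+1}$ consists of $j$-good elements, then $\mathrm{Check}^e(u_1,\dots,u_4;\lambda_{j+1})$ can be satisfied in $B$.

The independence in (I$_j$) is what makes the errors of different levels add rather than multiply.

Fix $j$, and assume these properties for $j-1$ if $j\ge1$. For $a\in W_j$ put $\Omega_{j,a}=\{z\in\Omega_j:z_{j,0}=a\}$. Call $a$ *weak* if more than a $\theta$-fraction of $\Omega_{j,a}$ is broken. The weak words have density at most $\beta_j/\theta$.

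**Claim.** For each non-weak $a\in W_j$ there is a set $K_a$ of keys, of density at most $\tau_j$, with the following property. Suppose $u\in\Omega$ and $v\in\Omega_j$ are $(j-1)$-good, have keys outside $K_a$, and satisfy $u_{j,s}=v_{j,s'}=a$. Then $\mathrm{Eq}_{s,s'}(u,v)$ holds in $B$. For $j=0$ the condition on keys is omitted.

*Proof.* First let $j=0$. The unbroken members of $\Omega_{0,a}$ have density at least $(1-\theta)/|W_0|>2\theta_0$ in $\Omega_0$. So one of them, $z$, has both $(u,z)$ and $(v,z)$ undamaged. Apply (R0).

Now let $j\ge1$ and $\sigma=\sigma_j$.

*Step 1: reading positions.* Say that $u$ *reads* $p\in\Pi_j$ if more than half of the $w\in\Omega_j$ with $p(w)=p$ are $(j-1)$-good and have $(u,w)$ undamaged.

For unbroken $u$, the fraction of $w\in\Omega_j$ failing these two conditions is at most $\beta_j+\theta+\theta_0\le3\theta$. So $u$ reads all but a $6\theta$-fraction of the positions. Any two unbroken elements therefore read at least $7/8$ of the positions in common. If $u$ and $v$ both read $p$, there is a *common witness* for $p$: a $(j-1)$-good $w\in\Omega_j$ with $p(w)=p$ and with $(u,w),(v,w)$ undamaged.

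*Step 2: a pool of intermediaries.* In this step, densities are relative to $\Omega_{j,a}$. On that set the key and the polynomial are uniform, and $X_{j-1}$ has density at most $\theta$.

Start with $K_a=\emptyset$, and let $\Gamma$ be the set of $(j-1)$-good members of $\Omega_{j,a}$. Its density is at least $1-2\theta$. For each of the at most $2^\sigma$ sets $P$ occurring in states, let $\Gamma_P$ denote the current members of $\Gamma$ that read all of $P$. We want the following property.

> $(*)$ If $\Gamma_P\ne\emptyset$, then for all keys $k,k'\notin K_a$, possibly equal, and every state $\nu$, there is $z\in\Gamma_P$ such that $h_z(k)$ and $h_z(k')$ both give the state $\nu$.

While $(*)$ fails for some $(P,k,k',\nu)$, add $k,k'$ to $K_a$, delete from $\Gamma$ all elements with these keys, and charge the step to $P$. If $P$ has now been charged $2^{4\sigma}$ times, also delete all of $\Gamma_P$. That set $P$ is then never charged again.

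The process stops with $|K_a|\le2\cdot2^{5\sigma}$, so $K_a$ has density at most $2^{-\sigma}$ among the keys.

When a set $\Gamma_P$ is deleted, it avoids $2^{4\sigma}$ events of the form "$h_z(k)$ and $h_z(k')$ both give $\nu$". Each event has probability at least $2^{-2\sigma}$. The events are pairwise independent, because they involve disjoint sets of keys and the values of $h_z$ are 4-wise independent. By Chebyshev's inequality, $\Gamma_P$ has density at most $2^{-2\sigma}$.

The total density deleted is thus at most $2\cdot2^{-\sigma}$. The final $\Gamma$ is nonempty and satisfies $(*)$, and all its keys lie outside $K_a$.

*Step 3: comparing words.* Call $(u,s)$ *admissible* if $u$ is $(j-1)$-good, $u_{j,s}=a$ and $\kappa(u)\notin K_a$. In particular, $(v,0)$ is admissible for every $v\in\Gamma$. We prove the following by lexicographic induction on $(i,|P|)$.

> $(**)$ If $(u,s)$ is admissible, $v\in\Gamma$, $\operatorname{st}(u,v)=(i,P)$, and both $u$ and $v$ read all of $P$, then $\mathrm{Agr}_s(u,v)$ holds in $B$.

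All the elements $u,v,z,w$ used below are $(j-1)$-good, so (III$_{j-1}$) supplies the Check atoms. If $(i,P)=(0,\emptyset)$, apply (R1). Otherwise define an earlier state $(i',P')$ and an element $w$ as follows.

* If $P\ne\emptyset$, pick $p\in P$ and put $(i',P')=(i,P\setminus\{p\})$. Let $w$ be a common witness for $p$.
* If $P=\emptyset$, put $i'=i-1$. By Step 1 and Lemma 7(2), choose $P'\vdash i$ read by both $u$ and $v$. Let $w$ be any common witness.

In both cases $v\in\Gamma_{P'}$. By $(*)$, some $z\in\Gamma_{P'}$ has $\operatorname{st}(u,z)=\operatorname{st}(v,z)=(i',P')$. By induction, $\mathrm{Agr}_s(u,z)$ and $\mathrm{Agr}_0(v,z)$ hold in $B$. The two Bit atoms with $b=C_a(p(w))$ are true in $A$ and undamaged. Also $(u,v,z,w)\in\Phi^1_j$. Rule (R2) now proves $(**)$.

Finally, take $u,v$ as in the Claim. Applying $(*)$ with $P=\emptyset$, choose $z\in\Gamma$ with $\operatorname{st}(u,z)=\operatorname{st}(v,z)=(n_j,\emptyset)$. By $(**)$, both $\mathrm{Agr}_s(u,z)$ and $\mathrm{Agr}_{s'}(v,z)$ hold in $B$. Apply (R3). ∎

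**Construction of $X_j$.** Let $U$ be the set of elements with a weak word in some slot of label $j$. Its density is at most $|S|\beta_j/\theta$. Let $U'$ be the set of $u\notin U$ with $\kappa(u)\in K_{u_{j,s}}$ for some $s$. For $j=0$, let $U'=\emptyset$.

The key depends only on label $j-1$. Hence, conditioned on any level and any value of label $j$, the set $U'$ has density at most $|S|\tau_j\le\theta$. Under the same conditioning, $X_{j-1}$ has density at most $\theta$.

Call an element *usable* if it is unbroken and outside $X_{j-1}\cup U\cup U'$. By the Claim, every true Eq atom between usable elements, with second argument in $\Omega_j$, holds in $B$.

Call $a\in W_j$ *poor* if, for some slot $s$, more than a $\theta$-fraction of the $v\in\Omega_j$ with $v_{j,s}=a$ are broken or in $U$. By Markov's inequality, the poor words have density at most $|S|(1+|S|/\theta)\beta_j/\theta$. Put
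$$X_j=X_{j-1}\cup U\cup U'\cup\{u:u_{j,0}\text{ is poor}\}.$$
The density bounds above give (I$_j$). Every $j$-good element is usable, which gives (II$_j$).

It remains to prove (III$_j$). By (1), a uniform element of $\Omega_j$ is unusable with probability at most $3\theta$. The same bound holds after conditioning one slot of label $j$ to equal a given non-poor word.

Take the random assignment of Lemma 8(3) for the words $x_k=(u_k)_{j,0}$, none of which is poor. Choose $g_\gamma\in\Omega_j$ uniformly subject to having the assigned tuple in the slots of $\gamma$. Choose $f_\xi\in\Omega_j$ uniformly subject to having the assigned value of $\xi$ in slot $0$.

Each of these $21$ elements is uniform on $\Omega_j$, possibly conditioned on one slot being $x_k$. So all of them are usable with probability at least $1-63\theta>0$. In that event every atom of $\mathrm{Check}^e$ holds in $B$. This proves (III$_j$) and completes the induction.

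At least a $(1-2\theta)$-fraction of $\Omega_L$ is $L$-good. For such an element $v$, property (II$_L$) gives $\mathrm{Eq}_{0,0}(v,v)$ in $B$, and (R4) gives $Z(v,v)$. This proves Proposition 6, and with it Theorem 1. ∎

## 4. Proof of Theorem 2

We iterate the cylinder regularity lemma of Duke, Lefmann and Rödl [DLR], as Conlon and Fox do. We use an entropy potential as in [Fo], with an extra term for heavy vertices.

Let $(G,D)$ be $\varepsilon$-far from $\mathcal P$. By extendability we may delete the vertices of weight zero. Random points of a set are always drawn from $D$ conditioned on that set. Let $d(A,B)$ be the probability that independent random points of $A$ and $B$ are adjacent. For a colour $c\in\{\text{edge},\text{non-edge}\}$, let $d_c$ be $d$ or $1-d$ accordingly. Call $(A,B)$ *$\eta$-uniform* if, for all $A'\subseteq A$ and $B'\subseteq B$,
$$\Big|\mathbb E_{x\in A,\,y\in B}\big[(1_{xy\in E}-d(A,B))\,1_{A'}(x)1_{B'}(y)\big]\Big|\le\eta .$$

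**Lemma 9.** Given at most $r$ disjoint nonempty sets $V_i$, the product $\prod V_i$ can be partitioned into at most $K=4^{10r^2/\eta^2}$ boxes with the following property. With probability at least $0.9$, the box $\prod Q_i$ containing a random point has all pairs $(Q_i,Q_j)$, $i\ne j$, $\eta$-uniform.

*Proof.* While the conclusion fails, split each bad box into at most four boxes along witnessing sets $A',B'$. This increases $\mathbb E\sum_{i<j}d(Q_i,Q_j)^2$ by at least $\eta^2/10$, and that quantity is at most $r^2$. ∎

**The iteration.** Put $\alpha=\varepsilon/100$. By random choice, there is a partition into at most $\lceil1/\alpha\rceil$ parts such that two samples are distinct and in the same part with probability at most $\alpha$. Start with this partition.

Given a partition $\mathcal V=\{V_i\}$ with at most $r$ parts, where $r\ge1/\alpha$, set
$$h=\Psi(r),\qquad R=4^h,\qquad\rho=\tfrac14(2R)^{-h},\qquad\eta=\frac{\rho^h\alpha^{h^2}}{2h^2}.$$
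Apply Lemma 9. Call a vertex *heavy* if its weight is at least $\omega=\alpha/(20rKR^2)$, and *light* otherwise. Let $\mathcal V'$ be the common refinement of the sides of all boxes, with every heavy vertex split off as a singleton. It has at most $r2^K+1/\omega$ parts, which is bounded by $O(1)$ iterations of $g$ at $r$.

Let $\phi(x)=x\ln x+(1-x)\ln(1-x)$, and consider the potential
$$\sum_{A,B\in\mathcal V}D(A)D(B)\,\phi(d(A,B))+D(\text{union of the singleton parts of }\mathcal V).$$
Both terms are nondecreasing under refinement, and their sum lies in $[-\ln2,1]$. So within $\lceil2/\alpha\rceil$ steps there is a step $\mathcal V\to\mathcal V'$ at which each term grows by at most $\alpha$. Fix this step, and take a random box $\prod Q_i$ as in Lemma 9.

**Discarding parts.** Discard the parts of weight less than $\alpha/r$, whose total weight is at most $\alpha$. Also discard each non-singleton $V_i$ for which heavy vertices carry more than half the weight of $Q_i$. A random point of the random side $Q_i$ is a random point of $V_i$. Since the second term of the potential grows by at most $\alpha$, these further parts have expected total weight at most $2\alpha$.

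**Editing between parts.** Whenever $i\ne j$ and $d_c(Q_i,Q_j)<\alpha$, flip all pairs of colour $c$ between $V_i$ and $V_j$. The flips with $d_c(V_i,V_j)\le4\alpha$ cost at most $4\alpha$ in total.

To bound the other flips, write $x_c=d_c(V_i,V_j)$ and $y_c=d_c(Q_i,Q_j)$. Since $\mathbb Ey_c=x_c$,
$$\mathbb E\phi(d(Q_i,Q_j))-\phi(d(V_i,V_j))=\sum_c\mathbb E\big[y_c\ln(y_c/x_c)-y_c+x_c\big].$$
The bracket is nonnegative, and it is at least $x_c/3$ when $y_c\le x_c/4$. Multiply by $D(V_i)D(V_j)$ and sum over $i\ne j$. By Jensen's inequality, the left side is at most the growth of the first term of the potential. So the other flips have expected cost at most $3\alpha$.

Each of the following conditions fails with probability at most $0.1$, so we can fix a box satisfying all four:

* all its pairs are $\eta$-uniform;
* its measure is at least $1/(10K)$;
* the discarded weight is at most $21\alpha$;
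* the flips cost at most $34\alpha$.

In particular, $D(Q_i)\ge\alpha/(10rK)$ for every retained part.

**Editing inside parts.** Let $V_i$ be retained and not a singleton. The light vertices of $Q_i$ weigh at least $R^2\omega$ in total. So $R$ random light vertices of $Q_i$ are distinct with probability at least $1/2$, and in that case they contain a homogeneous $h$-set by Ramsey's theorem. By a union bound, there is a colour such that $h$ random points of $Q_i$ are distinct and homogeneous in that colour with probability at least $\rho$. Give all pairs inside $V_i$ this colour. The total cost is at most $\alpha$.

**Counting.** The edited graph on the retained parts is not in $\mathcal P$. Otherwise extendability would give $d_D(G,\mathcal P)\le(42+34+1)\alpha<\varepsilon$.

This graph fits the template whose parts are marked as above and whose allowed colours are those with $d_c(Q_i,Q_j)\ge\alpha$. So some $F\notin\mathcal P$ with at most $h$ vertices fits that template.

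Map each vertex of $F$ independently to a random point of the corresponding $Q_i$. Consider the probability that this map is injective and induces $F$. Replacing the colour indicator of one pair between different parts by its density changes this probability by at most $\eta$. Indeed, once the other points are fixed, the remaining factors split as a product of a $[0,1]$-valued function of each endpoint. So the probability is at least $\rho^h\alpha^{h^2}-h^2\eta\ge\eta$.

Hence $h$ samples from $D$ contain an induced $F$ with probability at least $\delta=\eta(\alpha/(10rK))^h$, and $h\lceil2/\delta\rceil$ samples suffice. This is at most $O(1/\varepsilon)$ iterations of $g$ at $1$.

If the forbidden graphs have at most $h$ vertices, with $h\ge2$, then $\Psi\le h$. In that case $g(x)\le2^{2^x}$ for $x\ge h$, which gives the tower bound. ∎

## 5. Proof of Theorem 3

We may assume that $\mathcal P$ is nonempty. Clearly (3) implies (1).

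That (1) implies (2) is the argument of [GS]. If $G_1$ is induced in $G_2$ and $D$ is uniform on $V(G_1)$, then $(G_1,D)$ and $(G_2,D)$ are indistinguishable. If heredity or extendability fails, we can choose such a pair so that one is in $\mathcal P$ and the other is at positive distance from it.

Now assume (2). We first show that $s_{\mathcal P}$ is finite, and then construct the estimator.

### 5.1 Finiteness of $s_{\mathcal P}$

We use the following form of a theorem of Austin and Tao [AT]. Let $\mathcal Q$ be a hereditary property of colourings of the nonempty vertex sets of size at most $k$, with finitely many colours. For every $\alpha>0$ there is $t$ such that every sufficiently large colouring satisfies one of two alternatives:

* $t$ uniform samples induce a non-member of $\mathcal Q$ with probability at least $0.9$;
* some member of $\mathcal Q$ has the same restriction as the colouring to all but an $\alpha$-fraction of the $k$-sets.

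Put $\alpha=\varepsilon/(4k)$. Fix a hypergraph on a set $X$. Encode its extensions to $X\sqcup Y$ by colouring each nonempty $e\subseteq Y$, $|e|\le k$, with $\{a\subseteq X:a\cup e\text{ is an edge}\}$. The encodings of members of $\mathcal P$ form a hereditary property $\mathcal Q$. Let $t(m)$ work for the finitely many such properties with $|X|\le m$.

As in [GS], we find a gap in the weights. Put $m_0=1$ and $m_{i+1}=m_i+\lceil10t(m_i)^2/\alpha\rceil$. Let $(G,D)$ be $\varepsilon$-far. For some $i\le1/\alpha$, the vertices with weight in $[1/m_{i+1},1/m_i)$ have total weight at most $\alpha$. Let $X$ be the set of heavier vertices, and $Y$ the set of lighter vertices of positive weight.

A sample of bounded size contains $X$ with probability at least $0.95$. So we may assume that $X$ is empty or $G[X]\in\mathcal P$. Then $D(Y)\ge\alpha$, since otherwise extendability gives distance at most $2k\alpha$.

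Blow up the colouring of $Y$ into very large classes, with proportions tending to $D(y)/D(Y)$. Colour arbitrarily the sets that meet a class twice. Suppose the second alternative holds for these blow-ups. Choosing one random representative from each class gives a member of $\mathcal P$ on $X\cup Y$ at expected cost at most $\alpha+o(1)$. Extending it to $V$ costs at most $k\alpha$ more, a contradiction.

So the first alternative holds. Moreover, $t(m_i)$ samples from $Y$ are distinct with probability at least $0.95$. Hence, together with $X$, they induce a non-member of $\mathcal P$ with probability at least $0.8$. A bounded sample from $D$ contains $X$ and $t(m_i)$ draws from $Y$ with probability at least $0.9$. Thus $s_{\mathcal P}(\varepsilon)<\infty$.

### 5.2 A simulation lemma

The next lemma replaces a colouring chosen after seeing a sample by one chosen independently of it. The proof is a finite, entropic version of the Aldous–Hoover argument, in the spirit of correlation rounding.

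Here a *colouring* maps the subsets of $V$ of size at most $k$, including $\emptyset$, to a set of at most $e^b$ colours, where $b\ge1$. Given samples $x_1,\dots,x_N$ and $I\subseteq[N]$, write $x_I=(x_i)_{i\in I}$. Write $F[I]$ for the restriction of a colouring $F$ to the subsets of $\{x_i:i\in I\}$.

**Lemma 10.** For each $k\ge0$ there is $C_k$ such that the following holds. Let $q\ge\max(k,2)$, $Q=[q]$, $0<\eta\le1$ and $N\ge(qb/\eta)^{C_k}$. Let $x_1,\dots,x_N$ be independent samples from any distribution $D$, and let the colouring $F$ be a symmetric function of them. Then there is a random colouring $F^*$, independent of the samples, such that $(x_Q,F[Q])$ and $(x_Q,F^*[Q])$ are within $\eta$ in total variation.

*Proof.* Use induction on $k$. For $k=0$, independence and symmetry bound the mutual information of $F$ and $x_Q$ by $b/\lfloor N/q\rfloor$. Take an independent copy of $F$ and apply Pinsker's inequality.

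Let $k\ge1$, and put $Z_J=F(\{x_i:i\in J\})$ for $|J|\le k$. For a $k$-set $I$ and a set $T$ disjoint from it, define
$$B_{I,T}=\big(x_{I\cup T},\ (Z_J)_{J\subseteq I\cup T,\ J\ne I}\big).$$
By symmetry, the conditional entropy $\mathrm H(Z_I\mid B_{I,T})$ depends only on $t=|T|$. Call it $a(t)$. It is nonincreasing and lies in $[0,b]$. So some $t\le q\lceil2bq^k/\eta^2\rceil$ satisfies $a(t)-a(t+q)\le\eta^2/(2q^k)$. Let $T$ be the last $t$ indices.

For $|e|<k$ define
$$F'(e)=\big(F(e\cup\{x_i:i\in J\})\big)_{J\subseteq T,\ |J|\le k-|e|}.$$
After padding, the logarithm of the number of colours of $F'$ is at most $(t+1)^kb$. The variable $\Lambda=(x_T,x_Q,F'[Q])$ carries exactly the information in $x_{Q\cup T}$ and in all the $Z_J$, $J\subseteq Q\cup T$, other than those with $J\in\binom Qk$. Likewise $B_{I,T}$ is equivalent to $(x_T,x_I,F'[I])$.

Given $\Lambda$, draw $\hat Z_I$ from the law of $Z_I$ given $B_{I,T}$, independently for $I\in\binom Qk$. By the chain rule, the relative entropy of $(\Lambda,(Z_I))$ with respect to $(\Lambda,(\hat Z_I))$ is
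$$\sum_I\big[\mathrm H(Z_I\mid B_{I,T})-\mathrm H(Z_I\mid\Lambda,(Z_{I'})_{I'<I})\big]\le q^k\big(a(t)-a(t+q)\big)\le\eta^2/2 .$$
So these two laws are within $\eta/2$ in total variation.

Suppose $x_I$ lists $k$ distinct vertices, forming a set $e$. By symmetry, the law of $\hat Z_I$ is then a function $\mu(x_T,e,F'|_e)$ that depends neither on $I$ nor on the order of the listing. On null events define $\mu$ arbitrarily.

Read the colour of each $k$-set of sampled vertices from the first $I$ that lists it; this takes care of repeated samples. It follows that $F[Q]$ is produced from $\Lambda$, up to error $\eta/2$, by the following procedure. A set of size less than $k$ gets the $J=\emptyset$ entry of its $F'$-colour. Each $k$-set $e$ independently gets a colour drawn from $\mu(x_T,e,F'|_e)$.

Given $x_T$, the colouring $F'$ is a symmetric function of the other $N-t$ samples. By induction it has an independent simulation with error $\eta/2$. To define $F^*$, draw a fresh copy of $x_T$, draw the corresponding simulation of $F'$, and apply the same procedure on all of $V$. The total error is at most $\eta$, and all parameters are polynomial in $qb/\eta$. ∎

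### 5.3 The estimator

Put $\eta=\varepsilon/8$ and $q=\max(k,s_{\mathcal P}(\eta))$. Draw $N=(q/\eta)^{O_k(1)}$ samples and output
$$\hat d=\min_{F\in\mathcal P,\ V(F)=V}\binom Nk^{-1}\Big|\Big\{I\in\tbinom{[N]}k:\{x_i:i\in I\}\in E(G)\triangle E(F)\Big\}\Big|.$$
By heredity and extendability, the minimum may equally be taken over the members of $\mathcal P$ on the sampled set. So $\hat d$ is determined by the sample. Using a fixed nearest member of $\mathcal P$ shows that $\mathbb E\hat d\le d_D(G,\mathcal P)$.

Choose a minimizer $F$ as a symmetric function of the samples, and apply Lemma 10. The resulting random hypergraph $F^*$ satisfies
$$\mathbb E\,d_D(G,F^*)\le\mathbb E\hat d+\eta\qquad\text{and}\qquad\Pr\big[F^*[Q]\notin\mathcal P\big]\le\eta .$$
Since $F^*$ is independent of the samples and $q\ge s_{\mathcal P}(\eta)$, it is $\eta$-far from $\mathcal P$ with probability at most $3\eta/2$. By the triangle inequality,
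$$d_D(G,\mathcal P)\le\mathbb E\hat d+\tfrac72\eta\le\mathbb E\hat d+\varepsilon/2 .$$

Changing one sample changes $\hat d$ by at most $k/N$. By the bounded differences inequality, $|\hat d-\mathbb E\hat d|\le\varepsilon/2$ with probability at least $2/3$. This proves (3). Lemma 5 gives the stated bound in terms of an arbitrary tester. ∎

## 6. Proof of Proposition 4

Let $\mathcal P$ consist of all bipartite graphs, together with all disjoint unions $C_m\sqcup B$ in which $m\ge3$ is odd and $B$ is bipartite, possibly with no vertices, and has at most $f(m)^2$ edges. This property is hereditary. It is closed under adding isolated vertices, so it is extendable. Each member has at most one odd cycle.

Suppose an $n$-vertex graph is $\varepsilon$-far from $\mathcal P$ under the uniform distribution. If $n\le2/\sqrt\varepsilon$, a polynomial sample sees the whole graph with probability at least $2/3$. Otherwise the graph is $\varepsilon/2$-far from bipartite even after the deletion of any one edge. By the bipartiteness tester of [GGR], a polynomial sample contains an odd cycle with probability at least $0.9$. With probability at least $0.9$, a second sample contains an odd cycle avoiding a given edge of the first. Their union induces a non-member of $\mathcal P$.

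For the lower bound, take $C_m\sqcup K_{n,n}$ with $n$ large, and spread weight $1/2$ uniformly on each component. Changing a pair inside the cycle costs $1/(2m^2)$. A repair that keeps the cycle must delete all but $f(m)^2$ edges of $K_{n,n}$, which costs $1/8-o(1)$. So this input is $1/(2m^2)$-far from $\mathcal P$. Yet every set of at most $f(m)$ vertices induces a member of $\mathcal P$. ∎

## 7. What remains open

Theorems 1 and 2 place the worst-case tower height between $\varepsilon^{-1/2}$ and $\varepsilon^{-1}$, and do not determine the exponent. The graph $H$ is large. The construction depends on forbidding non-edges, so it says nothing about non-induced removal.

## References

[AS] N. Alon and A. Shapira, A characterization of easily testable induced subgraphs, *Combin. Probab. Comput.* 15 (2006).

[AT] T. Austin and T. Tao, Testability and repair of hereditary hypergraph properties, *Random Structures Algorithms* 36 (2010); arXiv:0801.2179.

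[CF] D. Conlon and J. Fox, Bounds for graph regularity and removal lemmas, *Geom. Funct. Anal.* 22 (2012); arXiv:1107.4829.

[CS] G. Carenini and C. Seth, Testing implies distance estimation with polynomial loss, arXiv:2611.04276.

[DLR] R. Duke, H. Lefmann and V. Rödl, A fast approximation algorithm for computing the frequencies of subgraphs in a given graph, *SIAM J. Comput.* 24 (1995).

[Fo] J. Fox, A new proof of the graph removal lemma, *Ann. of Math.* 174 (2011).

[GGR] O. Goldreich, S. Goldwasser and D. Ron, Property testing and its connection to learning and approximation, *J. ACM* 45 (1998).

[Go] O. Goldreich, Testing graphs in vertex-distribution-free models, STOC 2019.

[GS] L. Gishboliner and A. Shapira, Testing graphs against an unknown distribution, STOC 2019; arXiv:1905.09903.

[IKOS] Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai, Zero-knowledge from secure multiparty computation, STOC 2007.

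[M] *A four-by-four obstruction to polynomial removal for ordered binary matrices*, arXiv:2610.15370.

[RS] I. Ruzsa and E. Szemerédi, Triple systems with no six points carrying three triangles, *Combinatorics (Keszthely, 1976)*, North-Holland, 1978.
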